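\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
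\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bd}{\mathbf d}
\newcommand{\bT}{\mathbf T}
\newcommand{\bG}{\boldsymbol\Gamma}
\newcommand{\Fl}{\mathscr F\!\ell}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Torsion-vanishing without a generic prime]{Torsion-vanishing for Siegel modular varieties without a generic prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the degrees in which a mod $\ell$ Hecke eigensystem can occur in the cohomology of a Siegel modular variety in terms of the irreducible constituents of its global Galois representation. There is no hypothesis on $\ell$ or on the eigensystem. For $\ell=2$ the bound is the one suggested by Arthur's conjectures, and it places all non-Eisenstein cohomology in the middle degree. For odd $\ell$ we obtain this concentration when the standard Galois representation is irreducible and not induced. The proof deforms a torsion class at many Taylor--Wiles primes until its Galois image is large, and compares the result with the tame monodromy of nearby cycles at parahoric level.
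\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The torsion-vanishing theorems of \cite{CS17,CS24,Kos,HL,YZ,CSh} confine a system of Hecke eigenvalues in the mod $\ell$ cohomology of a Shimura variety to one side of the middle degree, provided that it is generic at some auxiliary prime. The expectation behind these theorems involves no auxiliary prime:
\begin{itemize}
\item an eigensystem with irreducible Galois representation should occur only in the middle degree, and any occurrence below the middle degree should be accounted for by an Arthur $\SL_2$ in the global Galois representation.
\end{itemize}
See \cite[Conj.~B]{CG} and \cite[\S1.1]{CT} for the first half, and \cite{KS} for the role of the Arthur $\SL_2$.

This paper proves a global bound of this kind in the Siegel case. Let $G=\GSp_{2n}/\Q$ with $n\ge2$, let $K\subset G(\A_f)$ be a neat compact open subgroup, and let $\Sh_K$ be the Siegel modular variety, of dimension $d=n(n+1)/2$. Let $\ell$ be any prime and $k=\overline\F_\ell$. Let $\TT^S$ be the spherical Hecke algebra over $\Z_\ell$ away from a finite set $S$ containing $\ell$ and the bad primes. To a maximal ideal $\m\subset\TT^S$ in the support of $H^*_{(c)}(\Sh_K,\F_\ell)$ is attached a representation $\bar\rho_\m:\Gal_\Q\to\SO_{2n+1}(k)$, see \cite[Cor.~3.5.3]{CSh}. We write $V_\m$ for the semisimplification of the underlying $(2n+1)$-dimensional representation.

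Let $\Gamma_\m\subset\GL(V_\m)$ be the group generated by the elements of order prime to $\ell$ in the image of $\Gal_{\Q(\zeta_\ell)}$. Decompose $V_\m|_{\Gamma_\m}=\bigoplus_UU^{\oplus m_U}$ with the $U$ irreducible and distinct. Put $e_U=1$ if $U$ is self-dual of odd dimension, and $e_U=0$ otherwise. The integer $t=\sum_Ue_Um_U$ is odd, and we set
\[
\delta(\m)=\frac{t^2-1}8+\frac12\sum_U(\dim U-e_U)\Big\lfloor\frac{m_U^2}4\Big\rfloor .
\]
Thus $\delta(\m)=0$ exactly when $V_\m|_{\Gamma_\m}$ is multiplicity free and has only one self-dual constituent of odd dimension.

\begin{theorem}\label{thm:main}
For every prime $\ell$ and every $\m$ as above:
\begin{enumerate}
\item $H^i(\Sh_K,\F_\ell)_\m=0$ for $i<d-\delta(\m)$;
\item $H^i_c(\Sh_K,\F_\ell)_\m=0$ for $i>d+\delta(\m)$.
\end{enumerate}
\end{theorem}

When $\ell=2$, nothing is lost in passing to $\Gamma_\m$, and the expectation above holds in full.

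\begin{theorem}\label{thm:two}
Let $\ell=2$, and decompose $V_\m=\bigoplus_UU^{\oplus m_U}$ as a representation of $\Gal_\Q$. Then
\[
\delta(\m)=\frac12\sum_U\dim U\cdot\Big\lfloor\frac{m_U^2}4\Big\rfloor .
\]
In particular, $H^i(\Sh_K,\F_2)_\m=0$ for $i<d$ whenever $V_\m$ is multiplicity free. If $\bar\rho_\m$ is $\SO_{2n+1}$-irreducible, then $H^*_{(c)}(\Sh_K,\Z_2)_\m$ is torsion free and concentrated in degree $d$.
\end{theorem}

This is the range that Arthur's conjectures suggest. A parameter $\boxplus_j\,\phi_j\boxtimes\nu(m_j)$, with $\nu(m)$ the $m$-dimensional representation of $\SL_2$, has highest $\SL_2$-weight $\frac12\sum_j\dim\phi_j\lfloor m_j^2/4\rfloor$ in the spin representation. Modulo $2$ the cyclotomic character is trivial, so $\phi_j\boxtimes\nu(m_j)$ reduces to $m_j$ copies of the reduction of $\phi_j$. For instance, an eigensystem in $H^0$ has $\delta(\m)=d$.

\begin{corollary}\label{cor:irred}
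Let $\ell$ be any prime and let $V_\m$ be irreducible. Suppose that $V_\m$ is not induced from a proper open subgroup, or that $2n+1$ is prime to $\ell(\ell-1)$. Then $H^*_{(c)}(\Sh_K,\Z_\ell)_\m$ is torsion free and concentrated in degree $d$.
\end{corollary}

\begin{remark}
The closest earlier result is that of Caraiani and Shin \cite[Thm.~1.1]{CSh}. They prove (1) and (2) with $0$ in place of $\delta(\m)$, assuming that $\bar\rho_\m$ is unramified at a prime $p\ne\ell$ where no root takes the value $p$ on the semisimplified Frobenius. This was known for $n=2$ by Hamann--Lee \cite{HL} and for $\ell>2n$ by Yang--Zhu \cite{YZ}. For $\ell=2$ their hypothesis says that $\Frob_p$ has distinct eigenvalues on $V_\m$, so Theorem~\ref{thm:two} contains their theorem.

A generic prime need not exist when $\delta(\m)=0$. For $\ell=2$ and $n=2$, take $V_\m=\mathbf1\oplus(U_1\otimes U_2)$ with image $\SL_2(\F_2)^2$. This is $\SO_5$-irreducible, but all eigenvalues are cube roots of unity. For odd $\ell$ and $n=4$, take $V_\m=\mathbf1\oplus U\oplus U^\vee$ with $U=\chi\otimes(\mathbf 1\oplus\bar\omega\eta_1\oplus\bar\omega\eta_2\oplus\bar\omega\eta_1\eta_2)$. Here $\bar\omega$ is the cyclotomic character, $\eta_1\neq\eta_2$ have order $2$, $\chi\ne1$ has odd order, and $\eta_1,\eta_2,\chi$ are unramified at $\ell$.

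Bounds beyond the generic case, in terms of one auxiliary prime, were proved by Boyer \cite{Boy} for Harris--Taylor varieties and by Caraiani--Tamiozzo \cite{CT} for Hilbert modular varieties. They are conjectured in general by Koshikawa--Shin \cite{KS}.
\end{remark}

\begin{remark}
For odd $\ell$ we fall short of the expectation above in two ways. Our argument does not see cyclotomic twists, and it cannot separate distinct self-dual constituents of odd dimension. So for odd $\ell$, Theorem~\ref{thm:main} and \cite[Thm.~1.1]{CSh} each cover cases that the other does not. Neither says anything if $\ell=n=3$ and $V_\m$ is the sum of the seven nontrivial characters of a $(\Z/2)^3$-extension containing $\zeta_3$.

As in \cite{CSh}, the Galois representations come from Arthur's classification \cite{Art}, and our results have the same dependence on it.
\end{remark}

The proof has three parts. The first takes place at a prime $q\equiv1\bmod\ell$, at a level lying just below a parahoric subgroup with Levi quotient $M$. We show that a nonzero polynomial in the diamond operators, \emph{independent of $q$}, kills $H^i_c$ for $i>d+\delta(M)$, where $\delta(M)$ is explicit (Theorem~\ref{thm:annihilation}). This uses the torus action on the local model, in the spirit of the work of Haines--Rapoport \cite{HR} and Haines--Stroh (see \cite{Mar}) at $\Gamma_1(q)$-level. It also uses the Hodge--Tate period map to bound a cohomological dimension, as in \cite{Sch15,CGH}. An annihilator independent of the tame level was found for unitary groups in \cite{AHTW}; that operator vanishes modulo $\ell$ at the primes used here.

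The second part deforms a class in $H^i_c$ without changing its degree. We add $r$ Taylor--Wiles primes with the parahoric level structures of Thorne \cite{Tho} and Whitmore \cite{Whi}. The patched complex lives over a power series ring in $r$ variables, while its total rank $b$ does not depend on $r$. If $r>b^2$, all its differentials vanish along a curve. No Selmer group has to be killed, so no hypothesis on the Galois image arises. We then repeat the construction at the generic point of the curve. Patching at non-maximal primes goes back to Skinner--Wiles \cite{SkW}, see also Pan \cite{Pan}, and the use of ultraproducts to Scholze \cite{Sch18}.

Each deformation adds a one-dimensional torus to the Zariski closure of the Galois image. The third part finds the weights of the group that is generated in this way, a toral analogue of Serre's saturation. They determine a Levi subgroup with $\delta(M)=\delta(\m)$, to which the first part applies.

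\section{Notation}\label{s:notation}

The symplectic form defining $G$ pairs the basis vector $e_i$ with $e_{i'}$, where $i'=2n+1-i$. Let $T$ be the diagonal torus, $\Lambda=X_*(T)$, and $W$ the Weyl group. Let $y_i\in\Lambda$ act with weight $1$ on $e_i$, weight $-1$ on $e_{i'}$, and trivially on the other basis vectors. We write $\Lambda$ multiplicatively inside its group ring. The Artin map takes uniformizers to geometric Frobenius elements.

For $v\ne\ell$, let $\cH_v$ be the spherical Hecke algebra of $G(\Q_v)$ over $\Z_\ell$. Let $P_v\in\cH_v[X]$ be the polynomial with normalized Satake transform
\[
(X-1)\prod_{i=1}^n(X-y_i)(X-y_i^{-1}).
\]
For $v\notin S$, the characteristic polynomial of $\Frob_v$ on $V_\m$ is $P_v\bmod\m$, for a fixed embedding $\TT^S/\m\hookrightarrow k$.

A level $K=\prod_vK_v$ is \emph{small} if it lies in a principal congruence subgroup whose level is at least $3$ and prime to $\ell$.

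\subsection{Levi subgroups}

The letter $M$ denotes a standard Levi subgroup $\GL_{m_1}\times\dots\times\GL_{m_a}\times\GSp_{2m_0}$, with Weyl group $W_M$. It divides $\{1,\dots,2n\}$ into consecutive intervals $I_1,\dots,I_{2a+1}$ of lengths $m_1,\dots,m_a,2m_0,m_a,\dots,m_1$. Put
\[
\delta(M)=\frac{m_0(m_0+1)}2+\sum_{j=1}^a\Big\lfloor\frac{m_j^2}4\Big\rfloor .
\]

Let $\mathsf P\cong\A^n_k$ be the variety of polynomials $(X-1)F$, with $F$ monic and palindromic of degree $2n$. If $F$ is monic and $F(0)\neq0$, let $F^*$ be the monic polynomial whose roots are the inverses of those of $F$. An \emph{$M$-factorization} of a point $F$ of $\mathsf P$ is a factorization
\[
F=F_0\prod_{j=1}^aF_jF_j^*,\qquad\deg F_j=m_j\quad(1\le j\le a),
\]
into $2a+1$ pairwise coprime monic polynomials.

Let $\mathsf E$ be the variety of all $(2a+1)$-tuples of pairwise coprime monic polynomials of these degrees with nonzero constant terms. Multiplication $\mathsf E\to\A^{2n+1}$ is \'etale. The $M$-factorizations form the fixed locus $\mathsf E_M$ of an involution of $\mathsf E|_{\mathsf P}$ over $\mathsf P$. This locus is open and closed, so $\mathsf E_M\to\mathsf P$ is \'etale.

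\subsection{Auxiliary primes}

An \emph{auxiliary prime} is a prime $q>2n+1$ with $q\equiv1\bmod\ell^3$. We fix $q^{1/2}\in1+\ell\Z_\ell$ and a generator $\zeta$ of $\F_q^\times$, and we write $[\,\cdot\,]$ for Teichm\"uller lifts.

Given $M$, let $\p\subset G(\Z_q)$ be the group of matrices that are block upper triangular modulo $q$. Let $\Delta_q$ be the largest quotient of $(\F_q^\times/\pm1)^a$ of $\ell$-power order, and let $\gamma_j\in\Delta_q$ be the class of $\zeta$ in the $j$th factor. The determinants of the first $a$ diagonal blocks give a surjection $\p\to\Delta_q$, with kernel $\p_1$.

\section{Siegel Shimura varieties}\label{s:Siegel}

This section establishes the annihilation theorem at an auxiliary prime. It then derives the main theorems from Proposition~\ref{prop:postponed}, whose proof occupies \S\S\ref{s:local}--\ref{s:saturation}. Until \S\ref{ss:main}, fix $M$ with $a\ge1$, an auxiliary prime $q$, and $K^q$ such that $K^qG(\Z_q)$ is small. Choose $\varpi\in\C_q$ with $\varpi^{q-1}=-q$.

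\subsection{The Hodge--Tate period map}

For $K_q\subset G(\Z_q)$, let $\cS^\circ_{K_q}\subset\cS_{K_q}\overset{\jmath}{\hookrightarrow}\cS^*_{K_q}$ be the good reduction locus, the Shimura variety and its minimal compactification at level $K^qK_q$, as adic spaces over $\C_q$. Let $\pi:\cS^*_\infty\to\Fl$ be the Hodge--Tate period map at infinite level. If $\cY\subset\Fl$ is $K_q$-stable, then $\pi^{-1}(\cY)$ descends to a subset $\cS^*_{K_q}[\cY]$ of $\cS^*_{K_q}$. We use the same notation for $\cS$ and $\cS^\circ$.

We view $\Fl$ as the space of Lagrangian quotients of the standard representation. A point is given by an $n\times2n$ matrix $\Xi$. Its maximal minors $x_\Sigma$, for $\Sigma\subset\{1,\dots,2n\}$ of size $n$, are the Pl\"ucker coordinates. Call $\Sigma$ \emph{Lagrangian} if it contains exactly one element of each pair $\{i,i'\}$. We use the following known facts.

\begin{enumerate}
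\item[(G1)] Let $\Sigma$ be Lagrangian. The preimage under $\pi$ of a rational subset of a $G(\Q_q)$-translate of $\{|x_{\Sigma'}|\le|x_\Sigma|\text{ for all }\Sigma'\}$ comes from an affinoid at some finite level \cite[Thm.~3.3.18]{Sch15}.
\item[(G2)] At a rank one point given by an abelian scheme $A/\cO_C$, with $C$ complete and algebraically closed, $\Xi$ is the Hodge--Tate map $T_qA\otimes\cO_C\to\omega_{A^\vee}$. Its cokernel is killed by $\varpi$ \cite[Thm.~II.1.1]{Far}. The point of $\Fl$ determines $A[q^\infty]$ with its level structure \cite[Thm.~B]{SW}.
\item[(G3)] If $\cV\subset\Fl$ is open and $K_q$-stable, then restriction is an isomorphism $H^*(\cS_{K_q}[\cV],\F_\ell)\cong H^*(\cS^\circ_{K_q}[\cV],\F_\ell)$.
\item[(G4)] On an affinoid open of $\cS^*_{K_q}$, the sheaf $\jmath_!\F_\ell$ has no cohomology above degree $d$ (\cite{Han}, \cite[Thm.~7.3]{BM}).
\end{enumerate}

For (G3), it is shown in the proof of \cite[Thm.~3.2.1(2)]{CSh} that the direct images of $\F_\ell$ on $\mathrm{Bun}_G$ from the Igusa stack and from its good reduction locus agree. One pulls this back along the cohomologically smooth map $[\Fl/K_q]\to\mathrm{Bun}_G$.

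\subsection{Nearby cycles at parahoric level}

Let $\mathcal A$ be the usual model of $\Sh_{K^q\p}$ over $W(\overline\F_q)$. It classifies self-dual chains of isogenies
\[
A_0\to A_1\to\dots\to A_{2a+1}=A_0
\]
with composite $q$, in which $\mathcal G_j=\ker(A_{j-1}\to A_j)$ has order $q^{|I_j|}$. It is flat with reduced special fibre $\mathcal A_s$ \cite{Gor}, hence normal. The ordinary locus is dense in $\mathcal A_s$, since this holds at Iwahori level \cite{NG}.

The $\Delta_q$-torsor $\Sh_{K^q\p_1}\to\Sh_{K^q\p}$ is obtained from the determinants of the $\F_q$-local systems $\mathcal G_1,\dots,\mathcal G_a$. Let $\cL$ be the associated local system of free $\F_\ell[\Delta_q]$-modules of rank one. Put
\[
\alpha_j=\det(\Lie A_{j-1}\to\Lie A_j).
\]
Locally on $\mathcal A$ this is a function, well defined up to a unit. The next lemma is a version in families of Raynaud's formula for the determinant of a finite flat group scheme \cite[\S4]{Ray}.

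\begin{lemma}\label{lem:Kummer}
\'Etale locally on $\mathcal A$, the $\F_q^\times/\pm1$-torsor on the generic fibre given by $\det\mathcal G_j$ is the torsor of $\frac{q-1}2$th roots of $\alpha_j$. Here $\F_q^\times/\pm1$ is identified with $\mu_{(q-1)/2}$ by $c\mapsto[c]^2$.
\end{lemma}

\begin{proof}
Write $\mathcal G=\mathcal G_j$ and $m=m_j$. The functions $f$ on $\mathcal G$ with $f(cx)=[c]f(x)$ for all $c\in\F_q^\times$ form a vector bundle on $\mathcal A$ of rank $(q^m-1)/(q-1)$. Choose a local basis $(f_\mu)$ and representatives $(x_\nu)$ of the lines in $\F_q^m$. Then $u=\det(f_\mu(x_\nu))$ is a unit on the $\GL_m(\F_q)$-torsor of bases of the generic fibre of $\mathcal G$.

The group $\GL_m(\F_q)$ scales $u$ by a character, which factors through $\det$. A generator $g$ of $\F_{q^m}^\times$ permutes the lines cyclically, and $g^{(q^m-1)/(q-1)}$ is the scalar $\det g$. So $g$ scales $u$ by $\pm[\det g]$. As $\det g$ generates $\F_q^\times$, the function $u^2$ transforms by $[\det]^2$. Our torsor is therefore that of the $\frac{q-1}2$th roots of $u^{q-1}$, which is a unit on the generic fibre of the base.

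We compute the valuation of $u$ at a generic point of $\mathcal A_s$. After an extension of the valuation ring, $\mathcal G\cong\mu_q^e\times(\Z/q)^{m-e}$ and $|\alpha_j|=|q|^e$. The Oort--Tate coordinates $X_1,\dots,X_m$ take the values $\varpi[x_i]$ for $i\le e$, and $[x_i]$ for $i>e$, at the point $x\in\F_q^m$. As our basis we may take the monomials $\prod X_i^{r_i}$ with $0\le r_i<q$ and $\sum r_i\equiv1\bmod q-1$. For $e=0$ the resulting $u$ is a unit. By symmetry among the indices, in general $|u|=|\varpi|^{e\kappa}$, where $\kappa$ is the sum of $r_1$ over these monomials.

For given $r_1$ there are $(q^{m-1}-1)/(q-1)$ monomials, and one more if $r_1=1$. Hence
\[
\kappa=1+\frac{q(q-1)}2\cdot\frac{q^{m-1}-1}{q-1}\equiv1\bmod\frac{q-1}2 .
\]
By normality $u^{q-1}/\alpha_j^\kappa$ is a unit on the integral model. \'Etale locally it is a $\frac{q-1}2$th power, and the lemma follows.
\end{proof}

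At a point of $\mathcal A_s$, let $d_j$ and $d_j'$ be the dimensions of the cokernels of $\omega_{A^\vee_{j-1}}\to\omega_{A_j^\vee}$ and $\Lie A_{j-1}\to\Lie A_j$. They are upper semicontinuous, and $d_j+d'_j\ge|I_j|$ by the Hodge exact sequence. So the locus $\cU\subset\mathcal A_s$ where equality holds for all $j$ is open. It is the disjoint union of open subsets $\cU_\bd$, indexed by the values of $\bd=(d_j)_j$. Let $\cZ=\mathcal A_s\smallsetminus\cU$.

\begin{lemma}\label{lem:stalks}
For every $x\in\cZ(\overline\F_q)$ there is a nonzero $u\in\{-2,\dots,2\}^a$ such that $\gamma_1^{u_1}\cdots\gamma_a^{u_a}-1$ kills all the stalks $(R^i\Psi\cL)_x$.
\end{lemma}

\begin{proof}
The local model $\mathcal M$ classifies chains of rank $n$ direct summands $\mathcal F_j\subset\cO^{2n}$, for $0\le j\le2a+1$, with $\mathcal F_{2a+1}=\mathcal F_0$ and $\mathcal F_{2a+1-j}=\mathcal F_j^\perp$, such that multiplying the coordinates in $I_j$ by $q$ maps $\mathcal F_{j-1}$ into $\mathcal F_j$. By \cite[Ch.~3]{RZ}, an \'etale neighbourhood of $x$ has an \'etale map to $\mathcal M$ under which $\Lie A_\bullet$ is the pullback of $\cO^{2n}/\mathcal F_\bullet$. The image $y$ of $x$ can be moved by the parahoric group scheme. By the Bruhat decomposition we may therefore assume that, at $y$, each $\mathcal F_j$ is spanned by the $e_i$ with $i$ outside some set $\Sigma_j$. The set $\Sigma_0$ is Lagrangian.

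Let $\mathcal N\subset\mathcal M$ be the $T$-stable open neighbourhood of $y$ on which $(e_i)_{i\in\Sigma_j}$ is a basis of $\cO^{2n}/\mathcal F_j$ for all $j$. In these bases, $\alpha_j$ is a function on $\mathcal N$, and $\mathrm{diag}(t_i)\in T$ scales it by
\[
\prod_{i\in\Sigma_j}t_i\prod_{i\in\Sigma_{j-1}}t_i^{-1}.
\]
By Lemma~\ref{lem:Kummer}, we may compute the stalks on $\mathcal N$, with $\cL$ replaced by the Kummer sheaf of $(\alpha_1,\dots,\alpha_a)$.

If $\Sigma_0=\dots=\Sigma_a$, then all the $\Sigma_j$ are equal by duality, and $x\in\cU$. So there is a least $j_0\le a$ with $\Sigma_{j_0}\ne\Sigma_0$. Choose $i\in\Sigma_0\smallsetminus\Sigma_{j_0}$, and let $\Gm$ act on $\mathcal N$ through $y_i$. Then $\alpha_j$ has a weight $u_j\in\{-2,\dots,2\}$, and $u_{j_0}\ne0$.

The pullback of $\cL$ under the action map is $\mathcal K\boxtimes\cL$, where $\mathcal K$ is the tame rank one sheaf on $\Gm$ whose monodromy is generated by $\gamma_1^{u_1}\cdots\gamma_a^{u_a}$. By smooth base change, the pullback of $R^i\Psi\cL$ is $\mathcal K\boxtimes R^i\Psi\cL$. Restrict this to $\Gm\times\{y\}$. Since $y$ is fixed, we find that $\mathcal K\otimes(R^i\Psi\cL)_y$ is a constant sheaf, as required.
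\end{proof}

\subsection{A uniform annihilator}

Define a nonzero Laurent polynomial
\[
\theta_M=\prod_{0\ne u\in\{-2,\dots,2\}^a}(Z_1^{u_1}\cdots Z_a^{u_a}-1)^{d+1}\in\F_\ell[Z_1^{\pm1},\dots,Z_a^{\pm1}].
\]
It depends on neither $q$ nor $K^q$.

\begin{thm}\label{thm:annihilation}
The operator $\theta_M(\gamma_1,\dots,\gamma_a)$ kills $H^i_c(\Sh_{K^q\p_1},\F_\ell)$ for all $i>d+\delta(M)$.
\end{thm}

The points of $\cS^\circ_\infty$ that specialize into $\cU_\bd$ form a quasi-compact open set. Its image in the maximal Hausdorff quotient of $\Fl$ is compact. Let $\Fl_\bd\subset\Fl$ be the preimage of this compact set. It is closed and $\p$-stable. Membership in $\cU_\bd$ depends only on the chain of $q$-divisible groups. So by (G2) the sets $\Fl_\bd$ are disjoint, and if $\cV$ is the complement of their union, then $\cS^\circ_\p[\cV]$ is the tube of $\cZ$.

\begin{lemma}\label{lem:neighbourhood}
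Each $\Fl_\bd$ lies in a $\p$-stable quasi-compact open $\cY\subset\Fl$ such that $H^i(\cS^*_{\p_1}[\cY],\jmath_!\F_\ell)=0$ for $i>d+\delta(M)$.
\end{lemma}

\begin{proof}
\emph{Step 1: the Hodge--Tate matrix.} Take a rank one point of $\Fl_\bd$, coming from a chain $A_\bullet$ over $\cO_C$. Put $\omega_j=\omega_{A_j^\vee}$. In the exact sequence
\[
0\to\omega_j/\omega_{j-1}\to(\cO_C/q)^{|I_j|}\to\Lie A_j/\Lie A_{j-1}\to0,
\]
the outer terms are generated by $d_j$ and $|I_j|-d_j$ elements. Comparing elementary divisors shows that both are free over $\cO_C/q$. Hence the $q\omega_j/q\omega_0$ form a flag of direct summands of $\omega_0/q$, and $\sum d_j=n$.

Choose a basis of $\omega_0$ adapted to this flag. We have $e_i\in qT_qA_j$ for $i\in I_j$. So $\Xi$ is integral and block upper triangular modulo $q$, with diagonal blocks $\Xi_j$ of size $d_j\times|I_j|$. Modulo $q$, the block $\Xi_j$ is the map $(T_qA_j/T_qA_{j-1})\otimes\cO_C\to\omega_j/\omega_{j-1}$, whose cokernel is killed by $\varpi$ by (G2). Therefore $\Xi_j=E_j\Xi_j'$, where $\Xi'_j$ is surjective over $\cO_C$ and both $E_j$ and $\varpi E_j^{-1}$ are integral.

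The rows of $\Xi$ are mutually orthogonal. So the rows of $\Xi_j$ are orthogonal to those of $\Xi_{2a+2-j}$ modulo $q$, and the same holds for the $\Xi'_j$ modulo $q\varpi^{-2}$. This gives $d_j+d_{2a+2-j}\le|I_j|$, and equality holds because $\sum d_j=n$. Thus $(\Xi'_j)_j$ defines an $\cO_C/q\varpi^{-2}$-point of the $\Z_q$-scheme
\[
\mathsf F=\prod_{j=1}^a\mathrm{Gr}(d_j,m_j)\times\mathrm{LGr}(m_0,2m_0)\ \subset\ \prod_{j=1}^{2a+1}\mathrm{Gr}(d_j,|I_j|).
\]
Here $\mathrm{LGr}$ is the Lagrangian Grassmannian, and the embedding is by orthogonal complements. The relative dimension of $\mathsf F$ is at most $\delta(M)$.

\emph{Step 2: the set $\cY$.} Say that $\Sigma$ has \emph{type $\bd$} if $|\Sigma\cap I_j|=d_j$ for all $j$. Say that it is \emph{excessive} if $|\Sigma\cap(I_1\cup\dots\cup I_j)|>d_1+\dots+d_j$ for some $j$. Let $x_\bd$ be the vector of Pl\"ucker coordinates of type $\bd$, with the maximum norm. The sets of type $\bd$ also index the coordinates of the Segre--Pl\"ucker embedding of $\mathsf F$. Let $\|x\|_+$ be the maximum of all the $|x_\Sigma|$ and of the $|x_\Sigma/q|$ with $\Sigma$ excessive. Define a quasi-compact open set $\cY$ by
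\begin{equation}\label{eq:Y}
\|x\|_+\le|q|^{-1/2}\|x_\bd\|,\qquad|f(x_\bd)|\le|q|^{1/2}\|x_\bd\|^{\deg f},
\end{equation}
where $f$ runs over homogeneous generators of the ideal of $\mathsf F$.

At the point of Step 1, block triangularity gives $\|x\|_+\le1$ and $x_\bd\equiv\varepsilon x'\bmod q$. Here $\varepsilon=\prod\det E_j$, and $x'$ is the Segre--Pl\"ucker vector of $(\Xi_j')_j$. Since $q-1>2n$, we have $|\varepsilon|\ge|\varpi|^n>|q|^{1/2}$. Hence $\|x_\bd\|=|\varepsilon|$ and $f(x_\bd/\varepsilon)\equiv0\bmod q\varpi^{-n}$. So the inequalities \eqref{eq:Y} hold strictly at every rank one point of $\Fl_\bd$, and therefore $\Fl_\bd\subset\cY$.

Let $g\in\p$, and let $\bar g\in M(\Z_q)$ have the same diagonal blocks modulo $q$. We have $x_\Sigma(\Xi g)=\sum_{\Sigma'}x_{\Sigma'}(\Xi)\det g_{\Sigma',\Sigma}$. The minor $\det g_{\Sigma',\Sigma}$ is divisible by $q$ unless $\Sigma'$ meets every $I_1\cup\dots\cup I_j$ in at least as many elements as $\Sigma$ does. It follows that
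\[
\|xg\|_+\le\|x\|_+,\qquad\|(xg)_\bd-x_\bd\bar g\|\le|q|\,\|x\|_+ .
\]
On $\cY$ the last quantity is at most $|q|^{1/2}\|x_\bd\|$. Since $\bar g$ preserves $\mathsf F$, the set $\cY$ is $\p$-stable.

\emph{Step 3: cohomology.} Reduction of $x_\bd$ defines a continuous map from $\cY$ to the Zariski space of $\mathsf F_{\overline\F_q}$. It is invariant under $K(q)=\ker(G(\Z_q)\to G(\F_q))$. The target has a basis of open sets $\{x_\Sigma\ne0,\ h\neq0\}$, with $\Sigma$ Lagrangian of type $\bd$ and $h$ a homogeneous polynomial. The preimage of such a set is a bounded subset of the big cell $\{x_\Sigma=1\}$, cut out by $|h|=1$ and finitely many polynomial inequalities $|f|\le1$. So it is a rational subset of a $T(\Q_q)$-translate of the affinoid in (G1). Its preimage in $\cS^*_{K(q)}$ is the quotient of an affinoid by a finite group, hence is affinoid.

By (G4), the Leray spectral sequence and Grothendieck's vanishing theorem on $\mathsf F_{\overline\F_q}$, we get $H^i(\cS^*_{K(q)}[\cY],\jmath_!\F_\ell)=0$ for $i>d+\delta(M)$. A free resolution of the trivial representation of $\p_1/K(q)$ gives a left resolution of $\jmath_!\F_\ell$ on $\cS^*_{\p_1}[\cY]$ by sums of direct images of $\jmath_!\F_\ell$ from level $K(q)$. As $\cS^*_{\p_1}[\cY]$ has finite cohomological dimension, the vanishing descends to level $\p_1$.
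\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:annihilation}]
By (G3) and Berkovich's comparison theorem for tubes \cite[Cor.~3.5]{Ber},
\[
H^*(\cS_{\p_1}[\cV],\F_\ell)=H^*(\cS^\circ_\p[\cV],\cL)=H^*(\cZ,R\Psi\cL).
\]
The sheaves $R^i\Psi\cL$ vanish unless $0\le i\le d$. So Lemma~\ref{lem:stalks} shows that $\theta_M(\gamma)$ kills these groups. By Poincar\'e duality \cite[\S7.5]{Hub} it also kills $H^*_c(\cS_{\p_1}[\cV],\F_\ell)$, since $\theta_M(\gamma^{-1})=\theta_M(\gamma)$. Now consider the exact sequence
\[
H^i_c(\cS_{\p_1}[\cV],\F_\ell)\to H^i_c(\Sh_{K^q\p_1},\F_\ell)\to\bigoplus_\bd H^i(\cS^*_{\p_1}[\Fl_\bd],\jmath_!\F_\ell).
\]
For $i>d+\delta(M)$, each component of the second map factors through a group that vanishes by Lemma~\ref{lem:neighbourhood}. So the first map is surjective.
\end{proof}

\subsection{The main theorems}\label{ss:main}

The next proposition says that, for a suitable $M$, a nonzero class prevents the existence of any uniform annihilator. Its proof is completed in \S\ref{ss:end}.

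\begin{prop}\label{prop:postponed}
Let $K$ be small and $H^i_c(\Sh_K,\F_\ell)_\m\ne0$. There is an $M$ with $\delta(M)=\delta(\m)$ which has the following property. For every nonzero $\theta\in k[Z_1^{\pm1},\dots,Z_a^{\pm1}]$, there are an auxiliary prime $q$, a level $K'^q$ with $K'^qG(\Z_q)$ small, and $i'\ge i$ such that $\theta(\gamma)$ does not kill $H^{i'}_c(\Sh_{K'^q\p_1},k)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Poincar\'e duality replaces $\m$ by an ideal with the same $V_\m$ \cite[Lem.~2.2.1]{CSh}, so it suffices to prove (2). Let $K'\subset K$ be a small open normal subgroup. The spectral sequence $H_j(K/K',H_c^{i+j}(\Sh_{K'},\F_\ell))\Rightarrow H^i_c(\Sh_K,\F_\ell)$ allows us to assume, after enlarging $S$, that $K$ is small.

Suppose that $H^i_c(\Sh_K,\F_\ell)_\m\ne0$ with $i>d+\delta(\m)$. Take $M$ as in Proposition~\ref{prop:postponed}. Then $\delta(M)<d$, so $a\ge1$. The proposition with $\theta=\theta_M$ contradicts Theorem~\ref{thm:annihilation}.
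\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two} and Corollary~\ref{cor:irred}]
We use two general facts. First, a multiplicity free semisimple representation of a finite group over $k$ remains multiplicity free on a normal subgroup of $\ell$-power index. Indeed, for index $\ell$, an irreducible representation of the subgroup either induces irreducibly or extends uniquely.

Second, suppose that $\delta(\m)=0$ and that $V_\m$ contains no nonzero $U\oplus U^\vee$. For an eigensystem in the cohomology of the Borel--Serre boundary, the Galois representation factors through a proper Levi subgroup (see the proof of \cite[Thm.~3.5.4]{CSh}). So $H^*_c$ and $H^*$ agree after localizing at $\m$. By Theorem~\ref{thm:main} they are concentrated in degree $d$ with $\F_\ell$-coefficients. Hence with $\Z_\ell$-coefficients they are free and concentrated in degree $d$.

Let $\ell=2$. Then $\Gamma_\m$ has $2$-power index in the image of $\Gal_\Q$. By the first fact, the constituents of $U|_{\Gamma_\m}$ have multiplicity $m_U$ in $V_\m|_{\Gamma_\m}$, and they are nontrivial unless $U=\mathbf1$. By Fong's lemma, the trivial representation is the only self-dual irreducible one of odd dimension. So $t=m_{\mathbf1}$, which gives the formula for $\delta(\m)$.

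Suppose in addition that $\bar\rho_\m$ is $\SO_{2n+1}$-irreducible. Let $V'$ be the symplectic quotient of the standard representation by its radical. Isotropic subspaces of $V'$ correspond to totally singular subspaces of $k^{2n+1}$, so $V'$ has no nonzero invariant isotropic subspace. Hence $V'$ is an orthogonal sum of irreducible symplectic representations. These are distinct, as otherwise the graph of a suitable isomorphism would be isotropic. So $V_\m=\mathbf1\oplus V'$ is a sum of distinct self-dual irreducibles, and the second fact applies.

Finally let $\ell$ be arbitrary and $V_\m$ irreducible. Its restriction to $\Gal_{\Q(\zeta_\ell)}$ is multiplicity free because the quotient is cyclic. By the first fact, so is its restriction to $\Gamma_\m$. The number of constituents divides $2n+1$ and a number of the form $(\ell-1)\ell^c$, and $V_\m$ is induced if there is more than one. Under either hypothesis of the corollary, $V_\m|_{\Gamma_\m}$ is irreducible. So $\delta(\m)=0$, and the second fact applies.
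\end{proof}

\section{Some local representation theory}\label{s:local}

Fix $M$ and an auxiliary prime $q$.

\subsection{Hecke operators at level $\p_1$}

Let $M_1=M(\Q_q)\cap\p_1$. Extend $M(\Z_q)\to\Delta_q$ to $M(\Q_q)$ by taking the unit parts of the determinants. This extension and the Satake isomorphism identify the Hecke algebra of $(M(\Q_q),M_1)$ over $\Z_\ell$ with
\[
\cH_{M,q}=\Z_\ell[\Lambda]^{W_M}[\Delta_q].
\]
For $1\le i\le n$, put $\gamma(i)=\gamma_j$ if $i\in I_j$ with $j\le a$, and $\gamma(i)=1$ otherwise. For $u,v\in\Z$, define
\[
P_{u,v}=(X-1)\prod_{i=1}^n\big(X-y_i^u\gamma(i)^v\big)\big(X-y_i^{-u}\gamma(i)^{-v}\big)\in\cH_{M,q}[X].
\]
The following lemma is standard; compare \cite[\S2.2]{ACC}.

\begin{lemma}\label{lem:Hecke}
There is a homomorphism $\cH_{M,q}\to\Z_\ell[\p_1\backslash G(\Q_q)/\p_1]$, extending the natural map on $\Delta_q$, with the following property. Let $\Pi$ be an irreducible smooth $\overline\Q_\ell$-representation of $G(\Q_q)$. Then $\dim\Pi^{\p_1}\le|W|$. If $\xi$ is an eigencharacter of $\cH_{M,q}$ on $\Pi^{\p_1}$, then $\Pi$ is a subquotient of the normalized induction of a character $\chi$ of $T(\Q_q)$ such that the roots of $\xi(P_{u,v})$ are $1$ and the $\chi(y_i(q^u[\zeta]^v))^{\pm1}$.
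\end{lemma}

\begin{proof}
Let $P$ be the block upper triangular parabolic, with modulus character $\delta_P$. The group $\p_1$ has an Iwahori decomposition with respect to $P$. So $[M_1mM_1]\mapsto\delta_P^{1/2}(m)[\p_1m\p_1]$ is a homomorphism on the span of the positive elements $m$, compatible with the projection to the normalized Jacquet module $r_P(\Pi)$ \cite[\S\S6--7]{BK}. The whole algebra is obtained by inverting a strongly positive central element $z$.

The operator $[\p_1z\p_1]$ is the restriction of the operator attached to $z$ at pro-$q$ Iwahori level, which is invertible over $\Z[1/q]$ \cite{Vig}. The inverse preserves the $\p_1$-invariants of each irreducible complex representation, as these are finite-dimensional. Irreducible representations separate the Hecke algebra, so the inverse also preserves the $\p_1$-invariants of $\Z[1/q][G(\Q_q)/\p_1]$. Thus $[\p_1z\p_1]$ is invertible and the homomorphism extends.

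By Jacquet's lemma, $\Pi^{\p_1}\cong r_P(\Pi)^{M_1}$. An irreducible representation of $M(\Q_q)$ with $M_1$-fixed vectors is the twist of an unramified one by a character of $\Delta_q$. This gives the assertion about $\xi$. The dimension bound holds because a tame principal series has $|W|$-dimensional invariants under the pro-$q$ Iwahori subgroup.
\end{proof}

\subsection{Comparison with hyperspecial level}

Put $A=k[\Lambda]^W=\cH_q\otimes k$ and $B=k[\Lambda]^{W_M}$. These rings do not depend on $q$. The dual group of $G$ has simply connected derived group, so $B$ is finite free over $A$ \cite{Ste}. For a smooth $k[G(\Q_q)]$-module $\Pi$, the ring $A$ acts on $\Pi^{G(\Z_q)}$ and $B$ acts on $\Pi^\p$. Let $\iota:\Pi^{G(\Z_q)}\to\Pi^\p$ be the inclusion and $\tr$ the trace in the other direction.

\begin{lemma}\label{lem:identities}
The maps $\iota$ and $\tr$ are $A$-linear. Let $f\in B$, and write $\prod_{w\ne1}(X-wf)=\sum_jf_jX^j\in B[X]$, where $w$ runs over the nontrivial cosets in $W/W_M$. Then
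\begin{equation}\label{eq:identities}
\tr\circ f\circ\iota=\mathrm{Tr}_{B/A}(f),\qquad\sum_jf_j\circ\iota\circ\tr\circ f^j=\prod_{w\ne1}(f-wf).
\end{equation}
\end{lemma}

\begin{proof}
These are identities between maps of the permutation modules on $G(\Q_q)/G(\Z_q)$ and $G(\Q_q)/\p$. They may be checked on Iwahori invariants, which generate these modules. As $q=1$ in $k$, the Iwahori--Hecke algebra is $k[\Lambda\rtimes W]$, a fact used in a similar way in \cite{KT}. The invariants are the permutation modules on the cosets of $W$ and $W_M$, and each double coset operator becomes the corresponding double coset operator of $\Lambda\rtimes W$.

So we may replace $\Pi^{G(\Z_q)}\subset\Pi^\p$ by $E^W\subset E^{W_M}$, for a $k[\Lambda\rtimes W]$-module $E$. For $\mu\in\Lambda$, the operator $[W_M\mu W_M]$ is multiplication by the sum of the $W_M$-orbit of $\mu$. By Macdonald's formula with $q^{1/2}=1$, this orbit sum is also the Satake transform of $[M(\Z_q)\mu(q)M(\Z_q)]$. Hence $B$ acts through $B\subset k[\Lambda]$, and likewise for $A$. Finally $\tr=\sum_{w\in W/W_M}w$, and both identities follow by expanding.
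\end{proof}

\begin{cor}\label{cor:comparison}
Let $\Omega\supset k$ be algebraically closed, and let $s:k[\Lambda]\to\Omega$ be a $k$-algebra map whose stabilizer in $W$ lies in $W_M$. Let $R$ be a local $A\otimes_k\Omega$-algebra with residue field $\Omega$, lying over $s|_A$. Let $H$ be an $R$-module of finite dimension over $\Omega$, and $H'$ an $R\otimes_AB$-module. Suppose that $R$-linear maps $\iota:H\to H'$ and $\tr:H'\to H$ satisfy \eqref{eq:identities}. Then the localization $H'_s$ at $s|_B$ is isomorphic to $H$.
\end{cor}

\begin{proof}
The maps $\iota$ and $\tr$ induce $B$-linear maps $B\otimes_AH\to H'\to\Hom_A(B,H)$, whose composite is given by the trace form. By the hypothesis on the stabilizer, $B$ is \'etale over $A$ at $s$. So the composite is an isomorphism after localizing at $s$, and $(B\otimes_AH)_s\cong H$.

For $w\notin W_M$, the maps $s$ and $s\circ w$ differ on $B$. As $k$ is infinite, some $f\in B$ has $s(\prod_{w\ne1}(f-wf))\ne0$. The second identity then shows that $(B\otimes_AH)_s\to H'_s$ is surjective.
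\end{proof}

The lemma and the corollary hold with the same proofs for $r$ auxiliary primes at once, with $\Lambda^r$, $W^r$ and $W_M^r$ in place of $\Lambda$, $W$ and $W_M$.

\section{Global patching arguments}\label{s:patching}

Fix a small level $K$ and a degree $i$.

\subsection{Galois determinants}

Let $Q$ be a finite set of auxiliary primes outside $S$, each equipped with a Levi subgroup. Let $K_1(Q)$ be obtained from $K$ by putting $\p_1$ at each $q\in Q$. Set
\[
\TT(Q)=k\otimes\bigotimes_{v\notin S\cup Q}\cH_v\otimes\bigotimes_{q\in Q}\cH_{M,q}.
\]
Represent $\varinjlim_{K'}R\Gamma_c(\Sh_{K'},k)$ by a complex of injective smooth $G(\A_f)$-modules. Its $K'$-invariants compute $R\Gamma_c(\Sh_{K'},k)$, and all double coset operators act on these complexes; compare \cite[\S2]{NT}. In particular $R\Gamma_c(\Sh_{K_1(Q)},k)$ is an object of $D^b(\TT(Q))$. Let $P(Q)$ be a bounded above complex of projective $\TT(Q)$-modules representing it. If $\Delta$ is a product of some of the $\Delta_q$, then $\Delta$ acts freely on $\Sh_{K_1(Q)}$. So the trace identifies $P(Q)\otimes_{k[\Delta]}k$ with $R\Gamma_c(\Sh_{K_1(Q)}/\Delta,k)$ in the derived category of Hecke modules.

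We use determinants in the sense of Chenevier \cite{Che}.

\begin{prop}\label{prop:determinant}
There are an ideal $J(Q)\subset\TT(Q)$ and a $(2n+1)$-dimensional determinant $D_Q$ of a finite quotient of $\Gal_\Q$, valued in $\TT(Q)/J(Q)$, such that:
\begin{enumerate}
\item $J(Q)^c$ kills $H^*_c(\Sh_{K_1(Q)},k)$, where $c=(2d+1)|W|^{|Q|}$;
\item for $v\notin S\cup Q$, the characteristic polynomial of $\Frob_v$ is $P_v$;
\item for $q\in Q$, an element of $W_{\Q_q}$ corresponding to $q^u[\zeta]^v$ under the Artin map has characteristic polynomial $P_{u,v}$.
\end{enumerate}
\end{prop}

\begin{proof}
We follow Scholze's construction. Let $\TT_0$ be the evident $\Z_\ell$-form of $\TT(Q)$, and let $\widetilde H^*_c$ be compactly supported completed cohomology with $\F_\ell$-coefficients and tame level $K_1(Q)^\ell$. By \cite[Thm.~4.3.1]{Sch15}, which applies to all Hecke operators away from $\ell$, each finite subset of $\widetilde H^*_c$ is killed by the annihilator $\mathfrak a\subset\TT_0$ of some finite sum of spaces of holomorphic cusp forms of this tame level and of scalar weights greater than $n$.

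The groups $H^j(K_\ell,\widetilde H^*_c)$ are finite, and a continuous cocycle takes finitely many values. So we can choose one $\mathfrak a$ that kills them for all $j\le2d$. By Hochschild--Serre, $\mathfrak a^{2d+1}$ kills $H^*_c(\Sh_{K_1(Q)},\F_\ell)$. The ring $\TT_0/\mathfrak a$ is finite flat over $\Z_\ell$. The cuspidal spectrum is semisimple, so by the dimension bound in Lemma~\ref{lem:Hecke} the $|W|^{|Q|}$th power of its nilradical is zero. Let $R$ be its reduced quotient, and let $J(Q)$ be the kernel of $\TT(Q)\to R\otimes k$. This gives (1).

A homomorphism $R\to\overline\Q_\ell$ comes from a cuspidal automorphic representation with regular algebraic infinitesimal character. Restrict it to $\Sp_{2n}$, and let $\psi$ be the Arthur parameter of a cuspidal constituent \cite{Art}. There is a $(2n+1)$-dimensional Galois representation whose restriction to $W_{\Q_v}$ has the same semisimplification as $\phi_{\psi_v}$, for every $v\ne\ell$ \cite[Lem.~5.3.1]{CSh}. By M\oe glin \cite[\S4.1]{Moe}, all members of the packet of $\psi_v$ have the extended cuspidal support given by $\phi_{\psi_v}$. So if the local component at $v$ is a subquotient of the induction of a character $\chi$, this semisimplification is $\mathbf1\oplus\bigoplus_i(\chi\circ y_i)^{\pm1}$.

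Together with Lemma~\ref{lem:Hecke}, this gives (2) and (3) at every $\overline\Q_\ell$-point of $R$. The resulting determinant is valued in $R$, by Chebotarev and \cite[Ex.~2.32]{Che}. We reduce it modulo $\ell$.
\end{proof}

Fix $J(Q)$ and $D_Q$ for every $Q$.

\subsection{Limit eigensystems}

A \emph{tower} is a sequence $(Q_N)_{N\ge3}$ of ordered sets as above, in which every prime of $Q_N$ is $1$ modulo $\ell^N$, and in which the number of primes and their Levi subgroups do not depend on $N$. Let $\bT$ be the ring of sequences in $\prod_N\TT(Q_N)$, two sequences being identified if they agree for large $N$. Let $\mathcal P$ be the category of sequences of projective $\TT(Q_N)$-modules, defined for large $N$, with morphisms identified in the same way. Then $P=(P(Q_N))_N$ is a complex in $\mathcal P$. If $\Phi$ is a $k$-linear functor from $\mathcal P$ to vector spaces over a field $\Omega\supset k$, then $\bT\otimes_k\Omega$ acts on all its values.

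\begin{defn}
A \emph{limit eigensystem} (of degree $i$) consists of a tower, an algebraically closed field $\Omega\supset k$ and a $k$-algebra map $\lambda:\bT\to\Omega$ with the following property. For some $\Phi$ as above, the localization of $H^*(\Phi P)$ at $\ker(\bT\otimes_k\Omega\to\Omega)$ has finite total dimension and is nonzero in degree $i$.
\end{defn}

\begin{lemma}\label{lem:kill}
Let $\lambda$ be a limit eigensystem and $h=(h_N)\in\bT$. If $h_N$ kills $H^{i'}_c(\Sh_{K_1(Q_N)},k)$ for all $i'\ge i$ and all $N$, then $\lambda(h)=0$.
\end{lemma}

\begin{proof}
The element $h_N^{2d+1}$ is zero on $\tau_{\ge i}P(Q_N)$ in the derived category. So its action on $P(Q_N)$ factors, up to homotopy, through a projective resolution of $\tau_{<i}P(Q_N)$ placed in degrees less than $i$. Applying $\Phi$ shows that $h^{2d+1}$ kills $H^i(\Phi P)$.
\end{proof}

In particular $\lambda$ kills $\prod_NJ(Q_N)$. So the $D_{Q_N}$ give an $\Omega$-valued determinant of the abstract group
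\[
\bG=\prod_{N\ge3}\Gal_{\Q(\zeta_{\ell^N})}.
\]
By \cite[Thm.~2.12]{Che} it comes from a semisimple representation $\rho_\lambda:\bG\to\GL_{2n+1}(\Omega)$. By Chebotarev, all its characteristic polynomials lie in $\mathsf P(\Omega)$.

\begin{lemma}\label{lem:start}
If $H^i_c(\Sh_K,\F_\ell)_\m\ne0$, there is a limit eigensystem $\lambda$ such that $\rho_\lambda$ and $V_\m$ have the same characteristic polynomials on the diagonal subgroup $\Gal_{\Q(\zeta_{\ell^\infty})}\subset\bG$.
\end{lemma}

\begin{proof}
Take $Q_N=\emptyset$ and fix a non-principal ultrafilter. Let $\Omega$ be the ultrapower of $k$, let $\lambda$ be the ultrapower of the character given by $\m$, and let $\Phi$ be the ultraproduct functor. This functor is exact, so $H^*(\Phi P)=H^*_c(\Sh_K,k)\otimes_k\Omega$. An eigenvector for the character given by $\m$ is an eigenvector for $\lambda$.
\end{proof}

\subsection{Deforming a limit eigensystem}

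\begin{prop}\label{prop:deform}
Let $\lambda$ be a limit eigensystem over $\Omega$. Let $\sigma\in\bG$, let $(F_j)$ be an $M$-factorization of the characteristic polynomial of $\rho_\lambda(\sigma)$, and let $c\in\Z^a$. Let $\Omega'$ be an algebraic closure of $\Omega(\!(\epsilon)\!)$, with valuation ring $\cO$. Then there are a limit eigensystem $\lambda'$ over $\Omega'$ with values in $\cO$, an element $z\ne1$ of $1+\epsilon\Omega[\![\epsilon]\!]$, and elements $\phi,\tau\in\bG$ such that:
\begin{enumerate}
\item One of the sequences of primes in the tower of $\lambda'$ has Levi subgroup $M$, and there $\lambda'(\gamma_j)=z^{c_j}$ for all $j$.
\item The characteristic polynomials of $\rho_{\lambda'}$ reduce to those of $\rho_\lambda$, and $\rho_\lambda(\phi)=\rho_\lambda(\sigma)$.
\item Let $(F'_j)$ be the $M$-factorization for $\rho_{\lambda'}(\phi)$ that lifts $(F_j)$. In some basis, $\rho_{\lambda'}(\phi)$ and $\rho_{\lambda'}(\tau)$ are both upper triangular. A diagonal entry of $\rho_{\lambda'}(\tau)$ is $z^{c_j}$, $z^{-c_j}$ or $1$, according as the corresponding entry of $\rho_{\lambda'}(\phi)$ is a root of $F_j'$, $(F_j')^*$ or $F_0'$.
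\end{enumerate}
\end{prop}

\begin{proof}
Let $\Phi$ be a functor for $\lambda$, and put $\n=\ker(\bT\otimes_k\Omega\to\Omega)$. Put $H=H^*(\Phi P)_\n$, $b=\dim H$ and $r=b^2+1$.

\emph{Step 1: the new primes.} By Chebotarev, choose distinct auxiliary primes $q_{N,1},\dots,q_{N,r}$ outside $S\cup Q_N$, and decomposition groups at them, whose Frobenius elements agree with $\sigma_N$ on $\Q(\zeta_{\ell^N})$ and on the finite extension through which $D_{Q_N}$ factors. Give each of them the Levi subgroup $M$. Adding them to $Q_N$ yields a tower $(Q_N')$, with ring $\bT'$ and complex $P'$.

Let $A\subset B$ now denote the $r$-fold tensor powers of the rings in \S\ref{s:local}, and put $\Delta_N=\prod_{\nu=1}^r\Delta_{q_{N,\nu}}$. Then $A\subset\TT(Q_N)$ is the spherical Hecke algebra at the new primes, and
\[
\TT(Q'_N)=(\TT(Q_N)\otimes_AB)[\Delta_N].
\]
This ring is free over $\TT(Q_N)[\Delta_N]$.

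By Proposition~\ref{prop:determinant}(2), we can extend $\lambda|_A$ to $s:k[\Lambda^r]\to\Omega$ so that, in each of the $r$ factors, the $s(y_{i})$ with $i\in I_j$ are the roots of $F_j$, for $1\le j\le a$. The factors of an $M$-factorization are coprime, so the stabilizer of $s$ lies in $W_M^r$. Let $\lambda_0:\bT'\to\bT\otimes_AB\to\Omega$ be given by the augmentation of $k[\Delta_N]$ followed by $\lambda\otimes s$. Let $\n_0\subset\bT'\otimes_k\Omega$ be the corresponding maximal ideal.

The complex $P(Q'_N)\otimes_{k[\Delta_N]}k$ consists of projective $\TT(Q_N)$-modules, and it computes cohomology with level $\p$ at the new primes. The maps $\iota$ and $\tr$ lift to $\TT(Q_N)$-linear maps between this complex and $P(Q_N)$, and they satisfy \eqref{eq:identities} up to homotopy. Apply $\Phi$, take cohomology and localize at $\n$. Corollary~\ref{cor:comparison} gives an isomorphism of graded vector spaces
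\begin{equation}\label{eq:fibre}
H^*\big(\Phi(P'\otimes_{k[\Delta]}k)\big)_{\n_0}\cong H .
\end{equation}

\emph{Step 2: the patched complex.} Let $R_m=k[x_1,\dots,x_r]/(x_1,\dots,x_r)^m$. For $N$ large relative to $m$, there is a map $k[\Delta_N]\to R_m$ sending the element $\gamma_j$ at $q_{N,\nu}$ to $(1+x_\nu)^{c_j}$.

Let $F=(F_N)$ be a sequence of projective $\TT(Q'_N)$-modules. Then $F_N\otimes_{k[\Delta_N]}R_m$ is projective over $\TT(Q_N)\otimes_kR_m$. So it is a direct summand of $F^0_N\otimes_kR_m$, with $F_N^0$ free over $\TT(Q_N)$. As $\Phi$ is $k$-linear, it follows that $\Phi(F\otimes_{k[\Delta]}R_m)$ is free over $\Omega\otimes_kR_m$, compatibly with reduction in $m$. The same is true after localizing at $\n_0$, because flat modules over an Artinian local ring are free. Hence
\[
\widehat\Phi(F)=\varprojlim_m\Phi(F\otimes_{k[\Delta]}R_m)_{\n_0}
\]
is isomorphic, as a module over $\Omega[\![x]\!]=\Omega[\![x_1,\dots,x_r]\!]$, to the module of power series with coefficients in $\Phi(F\otimes_{k[\Delta]}k)_{\n_0}$.

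Thus $\widehat\Phi P'$ is a formal deformation of a complex of vector spaces with cohomology \eqref{eq:fibre}. By the homological perturbation lemma, it is homotopy equivalent over $\Omega[\![x]\!]$ to a complex with terms $H^j\otimes_\Omega\Omega[\![x]\!]$ and with differentials that vanish at $x=0$.

\emph{Step 3: the curve.} These differentials have at most $b^2<r$ matrix entries in all. By Krull's height theorem, the entries lie in a prime of $\Omega[\![x]\!]$ with one-dimensional quotient. Normalizing this quotient gives a local $\Omega$-algebra map $\Omega[\![x]\!]\to\Omega[\![\epsilon]\!]$ that kills all the entries but not all the variables. Fix $\nu$ such that the image $z$ of $1+x_\nu$ is not $1$.

The cohomology of $\widehat\Phi P'\otimes_{\Omega[\![x]\!]}\Omega[\![\epsilon]\!]$ is finite free over $\Omega[\![\epsilon]\!]$. Its reduction modulo $\epsilon$ is the left side of \eqref{eq:fibre}, as a $\bT'$-module. In particular it is nonzero in degree $i$. Put $\Phi'=\widehat\Phi\otimes_{\Omega[\![x]\!]}\Omega'$, and let $\lambda'$ be an eigencharacter of $\bT'$ on $H^i(\Phi'P')$. Then $\lambda'$ is a limit eigensystem. It takes values in $\cO$ and reduces to $\lambda_0$, and (1) holds at the primes $(q_{N,\nu})_N$.

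\emph{Step 4: the Galois representation.} By Chebotarev, $D_{Q_N}$ and $D_{Q'_N}$ have the same characteristic polynomials modulo $J(Q'_N)+J(Q_N)\TT(Q'_N)$. The map $\lambda_0$ kills $\prod_NJ(Q'_N)$ because $\lambda'$ does. It kills $\prod_NJ(Q_N)\TT(Q'_N)$ because $\lambda$ kills $\prod_NJ(Q_N)$ and $B$ is finite over $A$. So the characteristic polynomials of $\rho_{\lambda'}$ reduce to those of $\rho_\lambda$.

Let $\phi_N$ and $\tau_N$ be elements of the Weil group at $q=q_{N,\nu}$ that correspond to $q$ and $[\zeta]$. They define $\phi,\tau\in\bG$, and $\rho_\lambda(\phi)=\rho_\lambda(\sigma)$ by the choice of the primes. This proves (2).

Extend $\lambda'$ from the $\nu$th factor of $B$ to a map $k[\Lambda]\to\cO$ lifting $s$, and let $\beta_i$ be the image of $y_i$. For $j\le a$, the $\beta_i$ with $i\in I_j$ are the roots of $F'_j$. By Proposition~\ref{prop:determinant}(3), a word of total degrees $u,v$ in $\phi,\tau$ has characteristic polynomial $\lambda'(P_{u,v})$. By Brauer--Nesbitt, the semisimplification of $\rho_{\lambda'}$ on $\langle\phi,\tau\rangle$ is the sum of $\mathbf1$, the characters $(\phi,\tau)\mapsto(\beta_i,\lambda'(\gamma(i)))$ and their inverses. This is (3).
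\end{proof}

\section{Saturation of the Galois image}\label{s:saturation}

We first determine the group obtained from $\Gamma_\m$ by repeatedly adjoining the tori that appear in Proposition~\ref{prop:deform}. We then show that its elements are limits of values of the representations $\rho_\lambda$, which finishes the proof of Proposition~\ref{prop:postponed}.

\subsection{The saturation of a finite group}

Let $V$ be a finite-dimensional $k$-vector space and $h\in\GL(V)$. Let $e_\beta(h)$ be the projector onto the generalized $\beta$-eigenspace of $h$. For $\beta\in k^\times\smallsetminus\{\pm1\}$, define a cocharacter
\[
\nu_{h,\beta}(x)=1+(x-1)e_\beta(h)+(x^{-1}-1)e_{\beta^{-1}}(h).
\]
The \emph{saturation} of a subgroup $\Gamma\subset\GL(V)$ is the smallest subgroup $H\supset\Gamma$ that contains $\nu_{h,\beta}(k^\times)$ for all $h\in H$ and all $\beta\ne\pm1$.

\begin{prop}\label{prop:saturation}
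The saturation of $\Gamma_\m$ in $\GL(V_\m)$ contains an element whose characteristic polynomial has an $M$-factorization, for some $M$ with $\delta(M)=\delta(\m)$.
\end{prop}

\begin{proof}
Write $\Gamma=\Gamma_\m$. The saturation $H$ lies in the algebra $\mathcal E=\prod_U\End(U)$ spanned by $\Gamma$. So we may study it on $V=\bigoplus_UU$, where each constituent is taken once. If $h$ preserves a bilinear form, so does $\nu_{h,\beta}(x)$. Hence duality of $\Gamma$-modules is also duality of $H$-modules, and $V$ is self-dual for $H$.

The tori $\nu_{h,\beta}(k^\times)$ generate a closed connected normal subgroup $H^\circ$, and $H=\Gamma H^\circ$. The group $H^\circ$ is reductive, as $V$ is semisimple. Its linear span contains $e_\beta(h)$ for all $h\in H$ and $\beta\ne\pm1$. Let $T_H$ be a maximal torus of $H^\circ$. We claim:
\begin{itemize}
\item[($*$)] the nonzero weights of $T_H$ on $V$ have multiplicity one, and the zero weight space of $U$ has dimension $e_U$.
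\end{itemize}
Granting this, take a generic element of $T_H$. On $V_\m$ it has the eigenvalue $1$ with multiplicity $t$. For each $U$ it has $\dim U-e_U$ further eigenvalues of multiplicity $m_U$. These are distinct, differ from $\pm1$, and come in inverse pairs. This gives an $M$-factorization with $2m_0+1=t$ and $\delta(M)=\delta(\m)$. It remains to prove ($*$).

\emph{Step 1: the weights.} Let $\mu$ be a nonzero weight. For generic $h\in T_H$, the cocharacter $\nu_\mu=\nu_{h,\mu(h)}$ has weight $\pm1$ on $V_{\pm\mu}$ and is trivial on the other weight spaces. It commutes with $T_H$, so it lies in $T_H$. Thus the nonzero weights, taken up to sign, are linearly independent.

Moreover $\mu$ is the only weight on which $\nu_\mu$ is maximal. Choose a Borel subgroup for which $\nu_\mu$ is dominant. Then $\mu$ is the highest weight of every irreducible $H^\circ$-constituent $L$ in which it occurs. So $\mu$ determines $L$ up to isomorphism, $\dim L_\mu=1$, and the nonzero weights of $L$ form one Weyl orbit. In particular, if $p_\mu$ is the projector onto $V_\mu$, then $p_\mu gp_\mu\in kp_\mu$ for every $g$ in the span of $H^\circ$.

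\emph{Step 2: $\dim V_\mu=1$.} Let $N_\mu$ be the stabilizer of $\mu$ in the normalizer $N_H(T_H)$. Write $h\in H$ as $gw$, with $g\in H^\circ$ and $w\in N_H(T_H)$. If $p_\mu hp_\mu\ne0$, then $\mu$ and $w\mu$ are weights of the same $L$, so we can arrange that $w\in N_\mu$. By Step 1, the algebra $p_\mu\mathcal Ep_\mu=\prod_U\End(U_\mu)$ is therefore spanned by $N_\mu$.

Let $w\in N_\mu$. After multiplying $w$ by an element of $T_H$, we may assume that it has an eigenvalue $\beta\ne\pm1$ on $V_\mu$. By Step 1, $e_\beta(w)$ is scalar on $V_\mu$, so $\beta$ is the only eigenvalue. Hence $N_\mu$ has unipotent image in $\mathrm{PGL}(V_\mu)$, and it spans a local algebra. A local semisimple $k$-algebra equals $k$, so $\dim V_\mu=1$.

It follows that each nontrivial irreducible $H^\circ$-submodule $L$ occurs once in $V$. Let $L^*\subset V$ be the one dual to $L$.

\emph{Step 3: $H$ preserves $\{L,L^*\}$.} It is enough to consider $h\in\Gamma$ of order prime to $\ell$, since these elements generate $\Gamma$. Suppose that the orbit $L,hL,\dots,h^{c-1}L$ has length $c>1$. Let $\xi\in k$ be a primitive $c$th root of unity, and let $\Theta$ act by $\xi^j$ on $h^jL$. On the sum of the $h^jL$, every $h'\in hH^\circ$ satisfies $\Theta h'\Theta^{-1}=\xi h'$. But for $\beta\ne\pm1$, the projector $e_\beta(h')$ lies in the span of $H^\circ$ and so commutes with $\Theta$. It must then vanish on this sum. Thus the eigenvalues of $h'$ there are $\pm1$. So $c=2$, $\ell$ is odd, and $h'^2$ is unipotent on $L$ for all $h'\in hH^\circ$.

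Suppose that $hL\ne L^*$. Choose $h'\in hH^\circ$ normalizing $T_H$, and a nonzero weight $\mu$ of $L$. Then $\nu_\mu$ is trivial on $hL$, so $(\nu_\mu(x)h')^2$ acts on $L$ as $\nu_\mu(x)h'^2$. The operator $h'^2|_L$ has odd order, so the orbit of $\mu$ under it does not contain $-\mu$. On the sum of the weight spaces in this orbit, $\nu_\mu(x)h'^2$ has determinant $x$. This contradicts unipotence when $x\ne1$. Hence a constituent $U$ on which $H^\circ$ acts nontrivially is $L$ or $L\oplus L^*$.

\emph{Step 4: the zero weight of $L$.} Suppose that $L_0\ne0$. The module $L$ is generated from its highest weight line by the divided powers of the negative simple root vectors \cite[II.1.12]{Jan}. So $L_0$ is spanned by the images of the lines $L_{j\alpha}$, with $\alpha$ simple and $j>0$. In particular some $j\alpha$ is a weight, hence so is $-j\alpha$, and $L=L^*$.

Any two weights of the form $j\alpha$ are Weyl conjugate. So they have the same $j$, and their simple roots are conjugate. Two distinct conjugate simple roots are joined in the Dynkin diagram by a chain of simple edges. We would then find adjacent $\alpha,\alpha'$ such that $j\alpha$, $j\alpha'$ and $j(\alpha+\alpha')$ are all weights, contrary to Step 1. Therefore $\dim L_0=1$. By Step 3 the constituent containing $L$ is $U=L$. It has odd dimension, and it is self-dual because $U^\vee$ also contains $L$.

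\emph{Step 5: constituents on which $H^\circ$ is trivial.} Let $\bar\Gamma$ be the image of $\Gamma$ in $\GL(U)$ for such a $U$. All its eigenvalues are $\pm1$, so its elements of order prime to $\ell$ have order at most $2$. If $\ell=2$, then $\bar\Gamma=1$.

If $\ell$ is odd, then $\bar\Gamma$ is a $\{2,\ell\}$-group with elementary abelian Sylow $2$-subgroups. It is solvable by Burnside's theorem. It has no nontrivial normal $\ell$-subgroup, since $U$ is irreducible. So its Fitting subgroup is a $2$-group containing its own centralizer, and is therefore the unique Sylow $2$-subgroup. As $\bar\Gamma$ is generated by involutions, it equals this subgroup. In both cases $U$ is a character with $U^2=\mathbf1$.

Steps 4 and 5 show that if $U_0\ne0$, then $\dim U_0=1=e_U$. Conversely, if $e_U=1$, then $U_0\ne0$ by the symmetry of the weights. This proves ($*$).
\end{proof}

\subsection{End of the proof}\label{ss:end}

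Keep $K$ and $i$ as in \S\ref{s:patching}. For $m\ge1$, let $\mathsf Y_m$ be the affine quotient of $\GL_{2n+1}^m$ over $k$ by simultaneous conjugation. Its coordinate ring is generated by the coefficients of the characteristic polynomials of words \cite{Don}. A \emph{limit point} of $\mathsf Y_m$ is the image of a tuple $(\rho_\lambda(\sigma_1),\dots,\rho_\lambda(\sigma_m))$, where $\lambda$ is any limit eigensystem and $\sigma_j\in\bG$. Let $\mathsf Z_m\subset\mathsf Y_m$ be the Zariski closure of the set of limit points.

Call a tuple in $\GL_{2n+1}(k)^m$ \emph{attainable} if its image lies in $\mathsf Z_m$. Any tuple of words in the entries of an attainable tuple is attainable.

\begin{lemma}\label{lem:attainable}
If $(h_1,\dots,h_m)$ is attainable, then so is $(h_1,\dots,h_m,\nu_{h_1,\beta}(x))$, for all $\beta\ne\pm1$ and $x\in k^\times$.
\end{lemma}

\begin{proof}
We may assume that $\beta$ is an eigenvalue of $h_1$, of multiplicity $m_1$. Let $M=\GL_{m_1}\times\GSp_{2(n-m_1)}$. The characteristic polynomial of the first entry maps $\mathsf Y_m$ to $\A^{2n+1}$ and $\mathsf Z_m$ to $\mathsf P$.

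Given $g\in\GL_{2n+1}^m$ and a factorization $F\in\mathsf E$ of the characteristic polynomial of $g_1$, let $\nu_{g,F}$ be the cocharacter with weights $1,-1,0$ on the kernels of the three factors evaluated at $g_1$. (For an $M$-factorization these are $F_1$, $F_1^*$, $F_0$.) It depends algebraically on $(g,F)$. Let $f$ be a function on $\mathsf Y_{m+1}$ that vanishes on $\mathsf Z_{m+1}$, and put
\[
\tilde f(g,F)=f(g,\nu_{g,F}(x)).
\]
This is invariant under conjugation. Invariants commute with flat base change, so $\tilde f$ is a function on $\mathsf Y_m\times_{\A^{2n+1}}\mathsf E$. We must show that it vanishes on $\mathsf Z_m\times_{\mathsf P}\mathsf E_M$. This scheme is \'etale over $\mathsf Z_m$, so the points above limit points are dense in it.

Take such a point, given by $\lambda$, elements $\sigma_1,\dots,\sigma_m$ and an $M$-factorization $F$ for $\rho_\lambda(\sigma_1)$. Apply Proposition~\ref{prop:deform} with $\sigma=\sigma_1$ and $c=1$. Put
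\[
g'=(\rho_{\lambda'}(\phi),\rho_{\lambda'}(\sigma_2),\dots,\rho_{\lambda'}(\sigma_m)).
\]
By part (2) of that proposition, $(g',F')$ defines an $\cO$-point of $\mathsf Y_m\times_{\A^{2n+1}}\mathsf E$ that reduces to the given point. So it suffices to show that $\tilde f(g',F')=0$.

Let $L$ be the Zariski closure of $\rho_{\lambda'}(\langle\phi,\tau\rangle)$ over $\Omega'$. It is upper triangular by part (3). Since $z$ has infinite order, the image of $L$ in the diagonal torus contains the matrix obtained from the diagonal of $\rho_{\lambda'}(\tau)$ by replacing $z$ with $x$. By the structure theory of trigonalizable groups, the semisimple part of $\rho_{\lambda'}(\phi)$ lies in a diagonalizable subgroup of $L$ that maps isomorphically onto this image. The element of that subgroup above our matrix is $\nu_{g',F'}(x)$.

Thus $\nu_{g',F'}(x)$ lies in the Zariski closure of $\rho_{\lambda'}(\bG)$. As $f$ vanishes on $\rho_{\lambda'}(\bG)^{m+1}$, we get $\tilde f(g',F')=0$.
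\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:postponed}]
The extension $\Q(\zeta_{\ell^\infty})/\Q(\zeta_\ell)$ is pro-$\ell$, so $\Gamma_\m$ lies in the image of $\Gal_{\Q(\zeta_{\ell^\infty})}$. By Lemma~\ref{lem:start}, every tuple in $\Gamma_\m$ is attainable. Each element of the saturation is reached from $\Gamma_\m$ in finitely many steps, by forming words and elements $\nu_{h,\beta}(x)$. So it is attainable, by Lemma~\ref{lem:attainable}.

Take $M$ as in Proposition~\ref{prop:saturation}. Then $\mathsf Z_1\subset\mathsf P$ meets the image of $\mathsf E_M$. This image is open, so it contains a limit point. That is, some $\rho_\lambda(\sigma)$ has a characteristic polynomial with an $M$-factorization.

Given $\theta\ne0$, choose $c\in\Z^a$ such that $\theta(Z^{c_1},\dots,Z^{c_a})$ is nonzero in $k[Z^{\pm1}]$. Apply Proposition~\ref{prop:deform} once more. The element $z$ is transcendental over $k$, so
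\[
\lambda'(\theta(\gamma))=\theta(z^{c_1},\dots,z^{c_a})\ne0 .
\]
By Lemma~\ref{lem:kill}, there are $N$ and $i'\ge i$ such that $\theta(\gamma)$ does not kill $H^{i'}_c(\Sh_{K_1(Q'_N)},k)$. The level $K_1(Q'_N)$ has the required form $K'^q\p_1$ at the distinguished prime $q$. This proves the proposition, and with it Theorem~\ref{thm:main}.
\end{proof}

\end{document}
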